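\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Dispersion of particle--hole pairs and uniform-in-time validity of Hartree dynamics for expanding Fermi gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
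We study $N$ fermions released from a trap in $\R^3$, in the coupled mean-field and semiclassical regime. We prove that the Hartree equation approximates the many-body evolution uniformly in time whenever the limiting Vlasov dynamics disperses. This is the case for every smooth short-range interaction if the trap is tight enough. The expected number of excitations over the Hartree state never exceeds $CN^{1/3}\sqrt{\log N}$, and the exponent $1/3$ is optimal. Earlier bounds grow doubly exponentially in time. The main tool is a dispersive estimate for the particle--hole kernel, uniform in the Planck constant.
\end{abstract}

\section{Introduction}

At low temperature, the exclusion principle forces trapped fermions to fill the one-particle levels up to the Fermi energy. Since the first realization of such a degenerate atomic gas \cite{DJ}, its properties have mostly been measured by switching off the trap and imaging the cloud after a long expansion. When collisions are rare, the expansion is modelled by a mean-field equation \cite{MPS}.

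The known derivations of this equation from the Schr\"odinger equation lose their accuracy at times of order $\log\log N$, where $N$ is the number of particles. For bosons, Nam, Rademacher and Soffer \cite{NRS} recently used the dispersion of pair excitations to control the fluctuations for all times. In this paper we carry their idea over to the Fermi gas and remove the restriction on time.

\subsection{Mathematical setting}

Let $\hbar=N^{-1/3}$ and $p=-i\hbar\nabla$. On the antisymmetric subspace of $L^2(\R^{3N})$ we consider
\begin{equation}
i\hbar\partial_t\psi_{N,t}=H_N\psi_{N,t},\qquad H_N=\sum_{j=1}^N\frac{p_j^2}{2}+\frac1N\sum_{i<j}v(x_i-x_j).
\end{equation}
The potential $v$ is real and even, and $v\in W^{\ell,1}(\R^3)$ for every $\ell$. No sign is assumed.

The initial state is the Slater determinant of $N$ lowest eigenfunctions of $h_W=p^2/2+W$, and $\omega_0$ is the projection onto their span. The trap $W$ is smooth, its derivatives of order at least two are bounded, and $W(x)\ge c|x|^2-C$. Put $\cE(y,\xi)=\xi^2/2+W(y)$ and define the Fermi energy $\mu$ by $|\{\cE\le\mu\}|=(2\pi)^3$. We assume that $\nabla W\neq0$ on $\{W=\mu\}$. These assumptions on $v$ and $W$ are in force throughout.

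The effective dynamics is the Hartree (or reduced Hartree--Fock) equation
\begin{equation}\label{eq:hartree}
i\hbar\partial_t\omega_t=[h_t,\omega_t],\qquad h_t=\frac{p^2}2+v*\rho_t,\qquad\rho_t(x)=N^{-1}\omega_t(x,x).
\end{equation}
Its solution is a projection of rank $N$, and we write $q_t=1-\omega_t$. The classical limit of \eqref{eq:hartree} is the Vlasov equation
\begin{equation}
\partial_tm_t+\xi\cdot\nabla_ym_t+F^\cl_t\cdot\nabla_\xi m_t=0,\qquad F^\cl_t=-\nabla v*\int m_t\,d\xi,
\end{equation}
with $m_0=(2\pi)^{-3}\one(\cE\le\mu)$. It has a unique global solution \cite{Dob}. Our only further hypothesis is that this classical gas disperses:
\begin{equation}\tag{D}\label{eq:D}
\int_0^\infty t\,\|F_t^\cl\|_{\infty}\,dt<\infty .
\end{equation}
This condition does not involve $N$. By Lemma \ref{lem:vlasov}, it holds as soon as $\{W\le\mu\}$ lies in a ball of radius $r_0$ with
\begin{equation}\label{eq:tight}
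r_0\,\|\nabla v\|_{\infty}^{1/3}\|\nabla v\|_{1}^{2/3}\le2 .
\end{equation}
For $W=\Omega^2|x|^2/2$ one has $r_0=2^{1/2}6^{1/6}\Omega^{-1/2}$. Thus our results hold unconditionally for every trap at weak coupling, and for every $v$ in a sufficiently tight trap.

We write $\br{x}=(1+|x|^2)^{1/2}$, and $\|\cdot\|$ for vector and operator norms. Constants $c,C,C_k>0$ may depend on $v$ and $W$, but not on $N$ or $t$. We always take $N\ge N_0(v,W)$.

\subsection{The particle--hole kernel}

A \emph{test function} is a real function $\chi$, supported in some ball of radius one, with $\|\chi\|_{C^5}\le1$. Let $\chi_z=\chi(\cdot-z)$. The interaction near the point $z$ creates particle--hole pairs with kernel $q_t\chi_z\omega_t$. We measure its size by
\begin{equation}
S_t(z)=\|q_t\chi_z\omega_t\|_{\HS}^2=\tfrac12\|[\chi_z,\omega_t]\|_{\HS}^2 .
\end{equation}

\begin{theorem}[Dispersion of the particle--hole kernel]\label{thm:disp}
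Assume \eqref{eq:D}. For every test function and all $t\ge0$,
\begin{equation}
\|S_t\|_{L^\infty(\R^3)}\le CN\hbar\,g_\infty(t),\qquad\|S_t\|_{L^2(\R^3)}\le CN\hbar\,g_2(t),
\end{equation}
where
\[
g_\infty(t)=\begin{cases}\br t^{-4/3},&t\le\hbar^{-1/2},\\ \hbar^{-1}t^{-3},&t>\hbar^{-1/2},\end{cases}
\qquad g_2(t)=\min\Big\{\Big(\frac{\log(2+t)}{\br t}\Big)^{1/2},\ \frac{1}{\hbar\br t^{3/2}}\Big\}.
\]
In particular, $\int_0^\infty g_\infty\,dt$ is bounded uniformly in $N$.
\end{theorem}

The choice of norm comes from \cite{NRS}. There, the bosonic pair kernel does not decay in Hilbert--Schmidt norm, but it does once one position variable is measured in $L^\infty$. For fermions, global commutator bounds of order $N\hbar$ hold initially \cite{FM} and are propagated in \cite{BPS} with a factor $e^{Ct}$. Local versions were propagated for short times in \cite{FPS}.

The proof in \cite{NRS} expands around the free flow, which would cost a factor $\hbar^{-1}$ here. Decay of the density, known uniformly in $\hbar$ for small data \cite{HH}, is not enough either: it gives only $S_t\le CN\br t^{-3}$, which loses the same factor. We recover it by combining the $f$-sum rule for the transported trap Hamiltonian with a local bound on the density of states at the Fermi surface.

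\subsection{Many-body dynamics}

Let $\gamma_{N,t}$ be the one-particle density matrix of $\psi_{N,t}$, with trace $N$. The operator
\[
\cN_t=d\Gamma(q_t)+N-d\Gamma(\omega_t)
\]
counts the particles outside the Hartree state and the holes inside it. We abbreviate $\br{B}_t=\br{\psi_{N,t},B\psi_{N,t}}$.

\begin{theorem}[Hartree approximation for all times]\label{thm:main}
Assume \eqref{eq:D}, and let
\[
\Lambda_N(t)=\min\big\{\br t\log(2+t),\ N^{1/3}(\log N)^{1/2}\big\}.
\]
Then $\br{\cN_t^k}_t\le C_k\Lambda_N(t)^k$ for all $k\in\mathbb N$ and $t\ge0$. Moreover $\|\gamma_{N,t}-\omega_t\|_\HS^2\le C\Lambda_N(t)$, and
\begin{equation}\label{eq:trace}
\sup_{t\ge0}\frac1N\Tr|\gamma_{N,t}-\omega_t|\le C\,\frac{(\log N)^{1/4}}{N^{1/3}} .
\end{equation}
\end{theorem}

In this scaling, the Vlasov equation was derived in \cite{NS,Sp}, and the Hartree equation for short times in \cite{EESY}. The closest earlier result is due to Benedikter, Porta and Schlein \cite{BPS}. For general semiclassical Slater determinants they prove $\br{\cN_t}_t\le C\exp(Ce^{Ct})$, and they show that the exchange term may be omitted. See \cite{PP} for another approach and \cite{BJPSS,PRSS,CLS} for mixed states and singular potentials. Near the stationary Fermi ball on a torus, an error linear in $t$ is obtained in \cite{BNPSS}. The introduction of \cite{BBM} gives a recent account of the time dependence of the known bounds. Results for all times exist for bosons \cite{DL,NRS} and for the passage from Hartree to Vlasov \cite{HH,Sm}. We know of no earlier one for the many-fermion problem in this regime.

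For bosons the number of excitations stays bounded in $N$ and $t$ \cite{NRS}, and for fermions it is bounded in $N$ at each fixed time. One might therefore expect a bound by a constant in Theorem \ref{thm:main}. This is false.

\begin{theorem}[Optimality of the exponent]\label{thm:lower}
Assume \eqref{eq:D}, and let $v\neq0$ have compact support. Then there is a time $t\in[N^{1/3},2N^{1/3}]$ at which
\[
\br{\cN_t^3}_t\ge cN\qquad\text{and}\qquad\br{\cN_t}_t\ge cN^{1/3}(\log N)^{-5/2}.
\]
\end{theorem}

We do not claim that the logarithms, or the rate in \eqref{eq:trace}, are optimal. Finally, the Wigner function of $\gamma_{N,t}$, followed along free trajectories, converges weakly to the Vlasov solution, uniformly in time.

\begin{corollary}\label{cor}
Assume \eqref{eq:D}. For every $\eta\in\R^6$,
\[
\lim_{N\to\infty}\,\sup_{t\ge0}\Big|\frac1N\Tr e^{i\eta\cdot(x-tp,\,p)}\gamma_{N,t}-\int e^{i\eta\cdot(y-t\xi,\,\xi)}m_t(y,\xi)\,dy\,d\xi\Big|=0 .
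\]
\end{corollary}

In particular, the momentum distribution after a long expansion is the one predicted by the Vlasov equation, however $N$ and $t$ tend to infinity.

\bigskip
\noindent\textbf{Structure of the paper.} Section \ref{sec:one} treats the one-body problem and ends with the proof of Theorem \ref{thm:disp}. Section \ref{sec:many} contains the many-body estimates and the proofs of the other three results.

\section{The particle--hole kernel}\label{sec:one}

We first describe the initial state in phase space. We then show that the Hartree density decays, follow the Fermi surface along the flow, and deduce Theorem \ref{thm:disp}.

\subsection{Properties of the initial state}

We use two standard facts \cite[Chapters 8 and 9]{DS}. By Weyl's law, the $N$-th eigenvalue $\mu_N$ of $h_W$ tends to $\mu$. By the semiclassical functional calculus, for $\varphi\in C_c^\infty(\R)$,
\begin{equation}\label{eq:calculus}
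\varphi(h_W)=\int_{\R^6}s_\hbar(\eta)\,e^{i\eta\cdot(x,p)}\,d\eta,\qquad\text{with $s_\hbar$ bounded in Schwartz space.}
\end{equation}
Choosing $\varphi$ with $\varphi(h_W)\omega_0=\omega_0$ gives $\|x^\alpha p^\beta\omega_0\|\le C_{\alpha,\beta}$.

For $\zeta=(y,\xi)$ let $\phi_\zeta[w](x)=\hbar^{-3/4}w((x-y)/\sqrt\hbar)e^{i\xi\cdot x/\hbar}$. The coherent state $\phi_\zeta$ corresponds to $w(u)=\pi^{-3/4}e^{-u^2/2}$. The map $(\cT f)(\zeta)=\br{\phi_\zeta,f}$ is an isometry into $L^2(\R^6,(2\pi\hbar)^{-3}d\zeta)$, and
\begin{equation}\label{eq:T0}
\|\cT x_j-y_j\cT\|=\|\cT p_j-\xi_j\cT\|=\sqrt{\hbar/2}.
\end{equation}
Let $m^N(\zeta)=(2\pi)^{-3}\|\omega_0\phi_\zeta\|^2$. Fix $\delta_0>0$ such that $\nabla\cE\ne0$ on $\Sigma=\{|\cE-\mu|\le3\delta_0\}$.

\begin{lemma}\label{lem:initial}
Let $|E-\mu|\le2\delta_0$. Then
\begin{equation}\label{eq:husimi}
\|\one(|h_W-E|\le\hbar)\phi_\zeta\|^2\le C\sqrt\hbar\,\Big\langle\frac{\cE(\zeta)-E}{\sqrt\hbar}\Big\rangle^{-2}\one_\Sigma(\zeta)+C\hbar^4\br\zeta^{-8}.
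\end{equation}
Moreover, $m^N\to m_0$ in $L^1$ and $\|\one(\cE>\mu+1)\cT\omega_0\|\to0$.
\end{lemma}

\begin{proof}
Put $W_y(u)=\hbar^{-1}\big(W(y+\sqrt\hbar u)-W(y)-\sqrt\hbar\,u\cdot\nabla W(y)\big)$. This function vanishes to second order at $0$, and its derivatives of order at least two are bounded uniformly in $y$ and $\hbar$. On the profile $w$, the operator $h_W-\cE(\zeta)$ acts as
\[
\sqrt\hbar\,(-i\xi\cdot\nabla+\nabla W(y)\cdot u)+\hbar(-\Delta/2+W_y).
\]
Hence $\|(h_W-\cE(\zeta))^4\phi_\zeta\|\le C\hbar^2\br\zeta^4$. Outside $\Sigma$ we have $|\cE(\zeta)-E|\ge c\br\zeta^2$, and \eqref{eq:husimi} follows there. In the same way, $m^N(\zeta)\le C_\epsilon\hbar^4\br\zeta^{-8}$ if $\cE(\zeta)\ge\mu+\epsilon$ and $N$ is large. Since $0\le m^N\le(2\pi)^{-3}$ and $\int m^N=1$, this proves the last two claims.

Now let $\zeta\in\Sigma$, and let $f$ be either $\phi_\zeta$ or $\hbar^{-1/2}(h_W-\cE(\zeta))\phi_\zeta$. It suffices to show $\|\one(|h_W-E|\le\hbar)f\|^2\le C\sqrt\hbar$ in both cases. We have $f=\phi_\zeta[w]$ with $w$ in a bounded set of Schwartz space. Let $\zeta(s)$ be the Hamiltonian flow of $\cE$. As in \cite{CR}, a direct computation gives, up to a phase,
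\[
e^{-ish_W/\hbar}f=\phi_{\zeta(s)}[w_s],\qquad i\partial_sw_s=(-\Delta/2+W_{y(s)})w_s .
\]
Commuting this equation with $u^\alpha\partial^\beta$ and using Gr\"onwall's lemma shows that $w_s$ stays bounded in Schwartz space for $|s|\le1$. There is $s_0\in(0,1)$ such that $|\zeta(s)-\zeta|\ge c|s|$ for $|s|\le s_0$ and $\zeta\in\Sigma$. For such $s$ we get $|\br{f,e^{-ish_W/\hbar}f}|\le C\br{s/\sqrt\hbar}^{-2}$. Choose $\vartheta\ge\one_{[-1,1]}$ with $\hat\vartheta\in C_c(-s_0,s_0)$. Then
\[
\br{f,\vartheta((h_W-E)/\hbar)f}\le C\int_{-s_0}^{s_0}\br{s/\sqrt\hbar}^{-2}ds\le C\sqrt\hbar .\qedhere
\]
\end{proof}

\subsection{Properties of the Vlasov and Hartree flows}

We start with the sufficient condition for \eqref{eq:D}, by an argument in the spirit of \cite{BD}.

\begin{lemma}\label{lem:vlasov}
Condition \eqref{eq:tight} implies \eqref{eq:D}.
\end{lemma}

\begin{proof}
Let $I(t)=\int_0^ts\|F_s^\cl\|_\infty ds$. Along a characteristic, $y-t\xi$ moves by at most $I(t)$. As long as $I\le r_0$, the support of $m_t(y,\cdot)$ therefore lies in a ball of radius $2r_0/t$. Thus $\|F_t^\cl\|_\infty\le\min\{a,bt^{-3}\}$, with $a=\|\nabla v\|_\infty$ and $b=\|\nabla v\|_1(2r_0)^3/(6\pi^2)$. This gives $I\le\frac32a^{1/3}b^{2/3}\le0.8\,r_0$. By continuity, $I\le r_0$ for all times.
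\end{proof}

The next lemma is an elementary instance of the calculus of double operator integrals \cite{BS}. It replaces the mean value theorem in Newton's equations for operators.

\begin{lemma}\label{lem:doi}
Let $n\ge0$ and $F\in C_b^{3n+5}(\R^3)$. There is a representation
\begin{equation}\label{eq:rep}
F(x)-F(y)=\sum_{j=1}^3(x_j-y_j)\int f_{j,\lambda}(x)\tilde f_{j,\lambda}(y)\,d\lambda
\end{equation}
over some measure space, with $\int\|f_{j,\lambda}\|_{C^n}\|\tilde f_{j,\lambda}\|_{C^n}d\lambda\le C_n\|F\|_{C^{3n+5}}$. If $F$ is a test function supported in $B(z,1)$, there is also one with
\begin{equation}\label{eq:weights}
\int\|\br{\cdot-z}^{7/8}f_{j,\lambda}\|_\infty\|\br{\cdot-z}^{7/8}\tilde f_{j,\lambda}\|_\infty\,d\lambda\le C .
\end{equation}
Let $\mathsf x$ and $\mathsf y$ each be a triple of commuting self-adjoint operators, possibly on different spaces. If $T$ and all $\mathsf x_jT-T\mathsf y_j$ are bounded, then
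\begin{equation}\label{eq:doi}
F(\mathsf x)T-TF(\mathsf y)=\sum_j\int f_{j,\lambda}(\mathsf x)\,(\mathsf x_jT-T\mathsf y_j)\,\tilde f_{j,\lambda}(\mathsf y)\,d\lambda .
\end{equation}
In particular, the norm of this operator is at most $C\|F\|_{C^5}\max_j\|\mathsf x_jT-T\mathsf y_j\|$.
\end{lemma}

\begin{proof}
Take $\theta\in C_c^\infty(B(0,1))$ equal to one near $0$. Put $r_j(u)=(\theta(u/2)-\theta(u))u_j/|u|^2$ and $M_j(x,u)=\theta(u)\int_0^1\partial_jF(x-su)\,ds$. With $u=x-y$,
\[
F(x)-F(y)=\sum_ju_j\Big[M_j(x,u)+\sum_{l\ge0}2^{-l}r_j(2^{-l}u)\big(F(x)-F(y)\big)\Big].
\]
We write $M_j(x,\cdot)$ and $r_j$ as Fourier integrals, which separates $x$ from $y$. Since $\|\hat M_j(\cdot,k)\|_{C^n}\le C\br k^{-2n-4}\|F\|_{C^{3n+5}}$ and $r_j\in C_c^\infty$, this proves the first claim.

If $F$ is supported in $B(z,1)$, the first term vanishes unless $x,y\in B(z,2)$. In each half of the $l$-th term, one variable lies in $B(z,1)$ and the other in $B(z,2^{l+2})$. Inserting these indicator functions gives \eqref{eq:weights}, because $\sum_l2^{-l}2^{7l/8}<\infty$.

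For \eqref{eq:doi}, multiply by $\one(|\mathsf x|\le R)$ on the left and by $\one(|\mathsf y|\le R)$ on the right. For Hilbert--Schmidt $T$, the resulting identity is \eqref{eq:rep} at the level of kernels. Both sides are weak-$*$ continuous in $T$, so it holds for bounded $T$. Finally let $R\to\infty$.
\end{proof}

Let $U_t$ be the propagator of $h_t$, let $F_t=-\nabla v*\rho_t$, and let $\kappa(t)=\sup_z\int_{B(z,1)}\rho_t\le1$. Sobolev's inequality on unit cubes gives $\|F_t\|_{C^n}\le C_n\kappa(t)$. The operators $x(t)=U_t^*xU_t$ and $p(t)=U_t^*pU_t$ satisfy
\begin{equation}\label{eq:newton}
\dot x(t)=p(t),\qquad\dot p(t)=F_t(x(t))
\end{equation}
on Schwartz space. Let $(X_t,P_t)(\zeta)$ be the classical flow of the \emph{same} force $F_t$. We compare the two by a Dobrushin-type argument (see \cite{GP} for a related coupling).

\begin{lemma}\label{lem:inter}
With $K(t)=\int_0^t\br s\kappa(s)\,ds$, we have
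\[
\br t^{-1}\|\cT x(t)-X_t\cT\|+\|\cT p(t)-P_t\cT\|\le C\sqrt\hbar\,e^{CK(t)} .
\]
\end{lemma}

\begin{proof}
Let $r(t)=\|\cT x(t)-X_t\cT\|$. We integrate \eqref{eq:newton} and its classical counterpart twice. By \eqref{eq:T0} and the boundedness of $F_t$, the function $r$ is locally bounded. By Lemma \ref{lem:doi},
\[
r(t)\le C\sqrt\hbar\br t+C\int_0^t(t-s)\kappa(s)r(s)\,ds .
\]
Apply Gr\"onwall's lemma to $r(t)/\br t$. The momentum difference is at most $C\sqrt\hbar+C\int_0^t\kappa r$.
\end{proof}

We now transfer dispersion from the Vlasov flow to the Hartree flow. As in \cite{HH}, we use the vector field $J_t=x-tp$.

\begin{proposition}\label{prop:decay}
On bounded time intervals, $F_t\to F_t^\cl$ uniformly, and $(X_t,P_t)$ converges uniformly to the Vlasov flow. If \eqref{eq:D} holds, then for all $t>0$
\begin{equation}\label{eq:decay}
\max_{|\alpha|\le2}\|J_t^\alpha\omega_t\|\le C,\qquad\|\rho_t\|_\infty\le Ct^{-3},\qquad\kappa(t)\le C\br t^{-3}.
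\end{equation}
\end{proposition}

\begin{proof}
We have $F_t(z)=-N^{-1}\Tr\nabla v(z-x(t))\omega_0$. For $t\le T$, Lemmas \ref{lem:doi} and \ref{lem:inter} give
\[
F_t(z)=-\int\nabla v(z-X_t(\zeta))\,m^N(\zeta)\,d\zeta+O_T(\sqrt\hbar).
\]
By Lemma \ref{lem:initial}, $\|F_t-F^\cl_t\|_\infty\le o(1)+C\|X_t-X_t^\cl\|_\infty$. The two flows differ by at most $C_T\int_0^t\|F_s-F_s^\cl\|_\infty ds$. Gr\"onwall's lemma proves the first claim.

Let $Y_n(t)=\max_{|\alpha|\le n}\|J_t^\alpha\omega_t\|\ge1$. The field $J_t$ commutes with $i\hbar\partial_t-p^2/2$, and $[J_t,f]=i\hbar t\nabla f$ for a function $f$. Hence, for $t'\le t$,
\begin{align}
Y_1(t)&\le Y_1(t')+\int_{t'}^ts\|F_s\|_\infty ds,\notag\\
Y_2(t)&\le Y_2(t')+\int_{t'}^t\big(2s\|F_s\|_\infty Y_1(s)+\hbar s^2\|\nabla F_s\|_\infty\big)ds.\label{eq:Y2}
\end{align}
By \eqref{eq:D} and the first claim, there is a constant $Y_*$, \emph{independent of $T$}, such that $Y_2\le Y_*$ on $[0,T]$ for $N\ge N_0(T)$.

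Next, $\sqrt{N\rho_t(x)}$ is the supremum of $|f(x)|$ over normalized $f$ in the range of $\omega_t$. Also $J_t=e^{ix^2/2\hbar t}(i\hbar t\nabla)e^{-ix^2/2\hbar t}$. The embedding $H^2\subset C^{1/2}$, used at scale $\hbar t$, bounds $|f|$ by $C(\hbar t)^{-3/2}Y_2$ and its H\"older seminorm by $C(\hbar t)^{-2}Y_2$. Therefore
\[
\|\rho_t\|_\infty\le Ct^{-3}Y_2^2,\qquad[\rho_t]_{C^{1/2}}\le Ct^{-3}(\hbar t)^{-1/2}Y_2^2 .
\]
Splitting $\rho_t$ into its mollification at scale one and the remainder gives $\|\nabla F_t\|_\infty\le C[\rho_t]_{C^{1/2}}$. So for $t\ge T\ge1$, inequality \eqref{eq:Y2} yields
\[
Y_2(t)\le Y_*+C\int_T^ts^{-3/2}Y_2(s)^3\,ds .
\]
Fix $T$ large in terms of $Y_*$. By continuity, $Y_2\le2Y_*$ for all times, and \eqref{eq:decay} follows.
\end{proof}

From now on we assume \eqref{eq:D}. In particular, $K(t)\le C$ in Lemma \ref{lem:inter}.

\subsection{Properties of the transported Fermi surface}

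Choose a real function $\varphi$ with $\varphi-(\mu+2)\in C_c^\infty(\R)$, such that $\varphi(E)=E$ on $[\min W,\mu+1]$ and $\varphi\ge\mu+1$ on $[\mu+1,\infty)$. Define
\[
A_t=U_t\big(\varphi(h_W)-\mu_N\big)U_t^*,\qquad\Pi_{t,\delta}=\omega_t\one(A_t\ge-\delta).
\]
The bounded operator $A_t$ commutes with $\omega_t$, and $A_t\omega_t\le0\le A_tq_t$.

\begin{lemma}\label{lem:double}
The commutators $[x_j,A_t]$ are bounded, and $\|[x_i,[x_j,A_t]]\|\le C\hbar^2\br t^2$.
\end{lemma}

\begin{proof}
Fix $t$. For $k\in\R^3$ put $B^k=e^{-ik\cdot x(t)/\hbar}Be^{ik\cdot x(t)/\hbar}$, and let $\partial$ denote derivatives in $k$. We must show $\|\partial^2A_0^k\|\le C\br t^2$. Solving \eqref{eq:newton} backwards gives
\begin{align*}
x(s)^k&=x(t)-(t-s)(p(t)+k)+\int_s^t(r-s)F_r(x(r)^k)\,dr,\\
p(s)^k&=p(t)+k-\int_s^tF_r(x(r)^k)\,dr .
\end{align*}
For fixed $\hbar$ and $t$, the map $k\mapsto F_r(x(r)^k)$ is smooth in norm, with derivatives bounded uniformly in $r\le t$. Indeed, its Dyson series around the free flow consists of products of $C_b^\infty$ functions of $x(t)+(r'-t)(p(t)+k)$, with $r'\in[r,t]$.

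By \eqref{eq:doi} with $T=1$,
\[
\partial F_r(x(r)^k)=\sum_j\int f_{j,\lambda}(x(r)^k)\,\partial x_j(r)^k\,\tilde f_{j,\lambda}(x(r)^k)\,d\lambda .
\]
We take $n=5$ in Lemma \ref{lem:doi}, so that the lemma applies again to $f_{j,\lambda}$ and $\tilde f_{j,\lambda}$. With \eqref{eq:decay} we get
\begin{align*}
\|\partial F_r(x(r)^k)\|&\le C\br r^{-3}\|\partial x(r)^k\|,\\
\|\partial^2F_r(x(r)^k)\|&\le C\br r^{-3}\big(\|\partial^2x(r)^k\|+\|\partial x(r)^k\|^2\big).
\end{align*}
Since $\int_0^\infty r\br r^{-3}dr<\infty$, Gr\"onwall's lemma gives $\|\partial^nx(s)^k\|+\|\partial^np(s)^k\|\le C\br t^n$ for $0\le s\le t$, first for $n=1$ and then for $n=2$. By Duhamel's formula,
\[
\|\partial^ne^{i\eta\cdot(x(0)^k,p(0)^k)}\|\le C\br\eta^n\br t^n,\qquad n=1,2.
\]
We conclude with \eqref{eq:calculus}.
\end{proof}

\begin{lemma}\label{lem:dos}
For $\delta\ge\hbar$ we have $\Tr\Pi_{t,\delta}\le CN\delta$. If also $\delta\le\delta_0$ and $t\le\hbar^{-1/2}$, then
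\begin{equation}\label{eq:dos}
\sup_z\Tr\br{x-z}^{-2}\Pi_{t,\delta}\le CN\delta\br t^{-5/3}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim is trivial for $\delta>\delta_0$. Otherwise we cover $[\mu_N-\delta,\mu_N]$ by $C\delta/\hbar$ intervals of length $2\hbar$. Integrating \eqref{eq:husimi} with the coarea formula shows that each contains at most $C\hbar^{-2}=CN\hbar$ eigenvalues. This proves the first claim, and \eqref{eq:dos} for $t\le1$.

Let $1\le t\le\hbar^{-1/2}$ and $Q=\br{x(t)-z}$. By Lemma \ref{lem:inter}, $\|\br{X_t-z}\cT Q^{-1}\|\le C$. Hence
\[
\|Q^{-1}f\|^2=\br{\cT Q^{-2}f,\cT f}\le C\|Q^{-1}f\|\,\|\br{X_t-z}^{-1}\cT f\| .
\]
We divide by $\|Q^{-1}f\|$, square, and sum over an orthonormal basis of the range of $\Pi_{0,\delta}$. By \eqref{eq:husimi},
\begin{equation}\label{eq:surface}
\Tr\br{x-z}^{-2}\Pi_{t,\delta}\le CN\delta\Big(\hbar^3+\sup_{|E-\mu|\le3\delta_0}\int\br{X_t-z}^{-2}d\sigma_E\Big),
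\end{equation}
where $\sigma_E$ is the surface measure on $\{\cE=E\}$. These hypersurfaces are compact and uniformly smooth, so a set of diameter $r$ has measure at most $Cr^5$.

Consider $\Psi_t=(X_t/t,\,tP_t-X_t)$, a symplectic diffeomorphism of $\R^6$. By \eqref{eq:decay} and Gr\"onwall's lemma, $|D_\zeta X_s|\le C\br s$. Since $tP_t-X_t=-y+\int_0^tsF_s(X_s)\,ds$, we get $|D\Psi_t|\le C\log(2+t)$, and $|tP_t-X_t|\le C$ on $\Sigma$. A symplectic matrix has the same norm as its inverse. So $\Psi_t^{-1}$ is Lipschitz with constant $C\log(2+t)$.

For $1\le R\le t$, the image under $\Psi_t$ of $\Sigma\cap\{|X_t-z|\le R\}$ lies in $B(z/t,R/t)\times B(0,C)$. This set is covered by $C(t/R)^3$ balls of radius $R/t$. Therefore
\[
\sigma_E(|X_t-z|\le R)\le C(R/t)^2\log^5(2+t).
\]
Summing over dyadic $R$ bounds the integral in \eqref{eq:surface} by $Ct^{-2}\log^6(2+t)\le Ct^{-5/3}$.
\end{proof}

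\subsection{Proof of Theorem \ref{thm:disp}}

\begin{proof}
We may assume $\supp\chi\subset B(0,1)$, and we omit the index $t$. Since $S(z)\le N\int\chi_z^2\rho$, Proposition \ref{prop:decay} gives
\begin{equation}\label{eq:trivial}
\|S\|_1\le CN,\qquad\|S\|_\infty\le CN\br t^{-3},\qquad\|S\|_2\le CN\br t^{-3/2}.
\end{equation}

To gain a factor $\hbar$ we use the $f$-sum rule. Expanding the commutators, inserting $1=\omega+q$ and using the signs of $A$, we find
\[
D(z):=\tfrac12\Tr\omega[\chi_z,[A,\chi_z]]=\||A|^{1/2}q\chi_z\omega\|_\HS^2+\|q\chi_z\omega|A|^{1/2}\|_\HS^2 .
\]
On the range of $\omega-\Pi_\delta$ we have $|A|\ge\delta$. Thus, for every $\delta>0$,
\begin{equation}\label{eq:split}
S(z)\le\Tr\chi_z^2\Pi_\delta+\delta^{-1}D(z).
\end{equation}
Applying \eqref{eq:doi} twice, with the weights \eqref{eq:weights}, and then Lemma \ref{lem:double}, we obtain
\[
\|\br{x-z}^{7/4}[\chi_z,[A,\chi_z]]\br{x-z}^{7/4}\|\le C\hbar^2\br t^2 .
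\]
Hence $D(z)\le CN\hbar^2\br t^2\int\br{x-z}^{-7/2}\rho(x)\,dx$. The weight is integrable, so
\begin{equation}\label{eq:Dbounds}
\|D\|_\infty\le D_*:=C_*N\hbar^2\br t^{-1},\qquad\|D\|_1\le CN\hbar^2\br t^2 .
\end{equation}

For $t\le\hbar^{-1/2}$, take $\delta=\hbar\br t^{1/3}$ in \eqref{eq:split}. By \eqref{eq:dos} and \eqref{eq:Dbounds}, both terms are at most $CN\hbar\br t^{-4/3}$. Together with \eqref{eq:trivial}, this proves the $L^\infty$ bound.

We turn to the $L^2$ bound. Since $g_\infty\le C\br t^{-1}$, we can enlarge $C_*$ so that $\|S\|_\infty\le s_1:=D_*/\hbar$. Integrating \eqref{eq:split} with $\delta=\hbar\br t$ gives $\|S\|_1\le CN\hbar\br t$. For $0<s\le s_1$, choose $\delta=2D_*/s\ge\hbar$. Then $S(z)>s$ implies $\Tr\chi_z^2\Pi_\delta>s/2$, so Lemma \ref{lem:dos} gives $|\{S>s\}|\le CND_*s^{-2}$. With $s_0=s_1/\br t$,
\[
\|S\|_2^2\le2s_0\|S\|_1+\int_{s_0}^{s_1}2s\,|\{S>s\}|\,ds\le CND_*\log(2+t)\le C(N\hbar)^2\frac{\log(2+t)}{\br t}.
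\]
Together with \eqref{eq:trivial}, this completes the proof.
\end{proof}

\section{Many-body dynamics}\label{sec:many}

We first write the generator of the fluctuations in terms of local density operators. Then we prove Theorems \ref{thm:main} and \ref{thm:lower} and Corollary \ref{cor}.

\subsection{Fluctuation dynamics}

We work on the fermionic Fock space with the particle--hole decomposition of \cite{BPS}, and often omit the index $t$. Write $a_x=c_x+e_x^*$, where $c_x=a(q(\cdot,x))$ annihilates a particle and $e_x=a^*(\omega(\cdot,x))$ annihilates a hole. For $B\subset\R^3$ let $\cN(B)=\int_B(c_x^*c_x+e_x^*e_x)\,dx$, so that $\cN=\cN(\R^3)$. For a real bounded function $f$,
\[
\delta n(f):=d\Gamma(f)-\Tr f\omega=b(f)+b^*(f)+d(f),
\]
where
\[
b(f)=\int f(x)e_xc_x\,dx=d\Gamma(\omega fq),\qquad d(f)=\int f(x)(c_x^*c_x-e_x^*e_x)\,dx .
\]
The operator $b(f)$ lowers $\cN$ by two, and $d(f)$ commutes with $\cN$.

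\begin{lemma}\label{lem:b}
Let $s=\|qf\omega\|_\HS^2$ and $B=\supp f$. Then
\[
b^*(f)b(f)\le Cs\,\cN(B),\qquad b(f)b^*(f)\le Cs\,(1+\cN(B)),\qquad d(f)^2\le2\|f\|_\infty^2\,\cN\cN(B).
\]
\end{lemma}

\begin{proof}
Let $L=[\omega,f]$. Then $\|L\|_\HS^2=2s$ and $b(f)=\iint L(y,x)e_yc_x\,dx\,dy$. The kernel vanishes unless $x\in B$ or $y\in B$. Since $\|\int L(y,x)e_y\,dy\|\le\|L(\cdot,x)\|_2$, the part with $x\in B$, applied to a vector $\psi$, has norm at most $\|L\|_\HS(\int_B\|c_x\psi\|^2dx)^{1/2}$. In the remaining part $y\in B$, and we exchange the roles of $c$ and $e$. This proves the first bound. The second follows from $[b(f),b^*(f)]\le s$.

For the third, the Cauchy--Schwarz inequality gives $d\Gamma(qfq)^2\le d\Gamma(q)\,d\Gamma(qf^2q)$. The same inequality holds for the holes.
\end{proof}

Following the idea of \cite{PRSS,FPS}, we decompose $v$ into local pieces. There is a finite measure $\nu$ on pairs of test functions such that
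\begin{equation}\label{eq:v}
v(x-y)=\int d\nu(\chi,\chi')\int dz\,\chi_z(x)\chi'_z(y).
\end{equation}
To see this, take a real even $\theta\in C_c^\infty(B(0,1))$ such that $\Theta=\theta*\theta$ has $L^2$ norm one. Write $\Theta(r)v(r+u)=\int\beta(k,u)e^{ik\cdot r}dk$. Then $\iint\br k^{10}|\beta|\,dk\,du\le C\|v\|_{W^{14,1}}$. With $\theta_k(x)=e^{ik\cdot x}\theta(x)$, we have
\[
v(x-y)=\iint dk\,du\,\beta(k,u)\int dz\,\theta_k(x-z)\theta_{-k}(y+u-z).
\]
Taking the real part and normalizing the factors in $C^5$ gives \eqref{eq:v}.

On the $N$-particle sector we now have, up to a time-dependent scalar,
\begin{equation}\label{eq:gen}
H_N=d\Gamma(h_t)+\frac1N\cV_t,\qquad\cV_t=\frac12\int d\nu\int dz\,\delta n(\chi_z)\,\delta n(\chi_z').
\end{equation}
We denote by $\mathcal X$ the exchange operator, with kernel $v(x-y)\omega(x,y)$.

\begin{lemma}\label{lem:V}
Let $\psi_n$ be the component of a vector $\psi$ with $\cN=n$. The operator $\cV$ changes $\cN$ by $0$, $\pm2$ or $\pm4$, and for $r=2,4$,
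\[
|\br{\psi_{n+r},\cV\psi_n}|\le CN\hbar\Big[g_2(n+1)^{1/2}+g_\infty(n+1)+\hbar g_\infty^{1/2}(n+1)^{3/2}\Big]\|\psi_{n+r}\|\|\psi_n\| .
\]
\end{lemma}

\begin{proof}
Let $S$ and $S'$ be the functions of Theorem \ref{thm:disp} for $\chi$ and $\chi'$. Note that $\int\cN(\supp\chi_z)\,dz\le C\cN$. For $r=4$, Lemma \ref{lem:b} and the Cauchy--Schwarz inequality in $z$ give
\begin{align*}
&\int\|b(\chi_z)\psi_{n+4}\|\|b^*(\chi'_z)\psi_n\|\,dz\\
&\qquad\le C\Big[\|SS'\|_1^{1/2}(n+1)^{1/2}+\|SS'\|_\infty^{1/2}(n+1)\Big]\|\psi_{n+4}\|\|\psi_n\| ,
\end{align*}
and Theorem \ref{thm:disp} applies.

For $r=2$ the relevant terms are $b^*d$ and $db^*$. We have $[d(f),b^*(f')]=d\Gamma(qfqf'\omega-qf'\omega f\omega)$. By \eqref{eq:v}, this part of $\cV$ therefore equals
\[
\frac12\int d\nu\int dz\,\big[b^*(\chi_z)d(\chi_z')+b^*(\chi'_z)d(\chi_z)\big]-d\Gamma(q\mathcal X\omega).
\]
By Lemma \ref{lem:b}, the integral contributes at most $C(N\hbar g_\infty)^{1/2}(n+1)^{3/2}\|\psi_{n+2}\|\|\psi_n\|$. This has the required form, because $N\hbar=\hbar^{-2}$. As in the proof of Lemma \ref{lem:b}, the last term contributes at most $C\|\mathcal X\|_\HS(n+1)^{1/2}\|\psi_{n+2}\|\|\psi_n\|$. Finally, $\|\omega\|_\HS^2=N$ and $|\omega(x,y)|^2\le N^2\rho(x)\rho(y)$, so
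\[
\|\mathcal X\|_\HS\le C\min\{N^{1/2},N\br t^{-3/2}\}\le CN\hbar\,g_2 .
\]
In the last step we used $\min\{a,b\}\le a^{2/3}b^{1/3}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
The term $(n+1)^{3/2}$ in Lemma \ref{lem:V} prevents a direct Gr\"onwall argument. We use truncated weights, as in \cite{PP}. Let
\[
M=N^{1/2},\qquad w(n)=\min\{n+1,M\}^k,\qquad y_k(t)=\br{w(\cN_t)}_t .
\]
Then $y_k(0)=1$. Since $\cN_t$ is transported by $d\Gamma(h_t)$, equation \eqref{eq:gen} gives
\[
\dot y_k=i(N\hbar)^{-1}\br{[\cV_t,w(\cN_t)]}_t .
\]
For $r=2,4$ we have $0\le w(n+r)-w(n)\le C_k(n+1)^{k-1}\one(n+1<M)$. Also $\hbar M^{1/2}=\hbar^{1/4}$. Lemma \ref{lem:V} and H\"older's inequality therefore yield
\[
\dot y_k\le C_k\big(g_\infty+\hbar^{1/4}g_\infty^{1/2}\big)y_k+C_k\,g_2\,y_k^{1-1/(2k)} .
\]
From the definitions of $g_\infty$ and $g_2$,
\[
\int_0^\infty g_\infty\le C,\qquad\int_0^\infty g_\infty^{1/2}\le C\hbar^{-1/4},\qquad\Big(1+\int_0^tg_2\Big)^2\le C\Lambda_N(t).
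\]
For the last bound, split the integral at $\hbar^{-1}(\log N)^{-1/2}$. Gr\"onwall's lemma for $y_k^{1/(2k)}$ gives $y_k\le C_k\Lambda_N(t)^k$ for every $k$.

To remove the truncation, note that $\cN\le2N$ on the $N$-particle sector and that $\Lambda_N/M\le CN^{-1/7}$. Hence
\[
\br{\cN_t^k}_t\le y_k+(2N)^kM^{-7k}y_{7k}\le C_k\Lambda_N(t)^k .
\]

The remaining claims follow as in \cite{BPS}. Since $0\le\gamma_{N,t}\le1$,
\[
\|\gamma_{N,t}-\omega_t\|_\HS^2\le2\Tr\gamma_{N,t}q_t=\br{\cN_t}_t .
\]
The operator $\gamma_{N,t}-\omega_t$ has trace zero and at most $N$ negative eigenvalues. Its trace norm is thus at most $2\sqrt N\|\gamma_{N,t}-\omega_t\|_\HS$, which gives \eqref{eq:trace}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

At time $t_0=\hbar^{-1}$ the gas has density of order one in a volume of order $N$. We find $cN$ places where the interaction scatters two particles out of the Fermi sea, each with amplitude of order $\hbar$. We write $f\wedge f'=f\otimes f'-f'\otimes f$, and $v$ also denotes multiplication by $v(x_1-x_2)$.

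\begin{proof}
\emph{Step 1: localization in frequency.} Let $G=e^{ix^2/2}$, so that $G^*J_{t_0}G=i\nabla$. Put $\tilde\omega=G^*\omega_{t_0}G$ and $\mathsf P=\one(|i\nabla|\le R)$. We claim that, for a large fixed $R$,
\begin{equation}\label{eq:band}
\|(1-\mathsf P)\tilde\omega\|\to0 .
\end{equation}
The operator $J(t)=x(t)-tp(t)$ has derivative $-tF_t(x(t))$. By Lemmas \ref{lem:doi} and \ref{lem:inter},
\[
\|\cT J(t_0)-(X_{t_0}-t_0P_{t_0})\cT\|\le C\sqrt\hbar\log N .
\]
For large $R$ we have $|X_{t_0}-t_0P_{t_0}|\le R-1$ on $\{\cE\le\mu+1\}$. Apply Lemma \ref{lem:doi} to a smooth function that vanishes on $B(0,R-1)$ and equals one outside $B(0,R)$. The last claim of Lemma \ref{lem:initial} then gives \eqref{eq:band}.

\emph{Step 2: choice of orbitals.} The density of $\mathsf P\tilde\omega\mathsf P$ is bounded by the constant density of $\mathsf P$. By \eqref{eq:newton}, $\|x\omega_{t_0}\|\le Ct_0$. Together with \eqref{eq:band}, this shows that $\mathsf P\tilde\omega\mathsf P$ has mass at least $N/2$ in a ball of volume $CN$. Hence, for a large fixed $L$, it has mass at least $2$ in $B(z,L)$ for at least $cN$ points $z\in\mathbb Z^3$. Let $\tau_z$ denote translation by $z$. For these points, $w_z=\tau_z^*\mathsf P\tilde\omega\mathsf P\tau_z$ belongs to
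\[
\mathcal K=\{w:\ 0\le w\le\mathsf P,\ \Tr\one_{B(0,L)}w\ge2\}.
\]
This set does not depend on $N$. It is weak-$*$ compact, because $\mathsf P\one_{B(0,L)}\mathsf P$ is trace class.

Every $w\in\mathcal K$ has rank at least two. So there are Schwartz functions $u_1,u_2$ with $\Psi=wu_1\wedge wu_2\ne0$. The function $\Psi$ is real analytic, and thus $v\Psi\neq0$. The Fourier transform of $v\Psi$ is supported in $|k_1+k_2|\le2R$. It is analytic in $k_1-k_2$, since $v$ has compact support. It therefore cannot vanish identically on $\{|k_1-k_2|>4R\}$, and on that part of its support $|k_1|,|k_2|>R$. So there are Schwartz functions $u_3,u_4$ with
\[
\mathsf Pu_3=\mathsf Pu_4=0,\qquad\br{u_3\otimes u_4,v\,(wu_1\wedge wu_2)}\ne0 .
\]
This matrix element is weak-$*$ continuous in $w$. By compactness, there are $c_0>0$ and a finite list of such quadruples, so that for each $w\in\mathcal K$ one of them gives a matrix element of modulus at least $3c_0$. One quadruple then serves for all $w_z$ with $z$ in a set $\mathcal Z$ of at least $cN$ points.

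For $z\in\mathcal Z$ and $t\ge t_0$ define
\[
\varphi_{j,z}=\omega_tU_tU_{t_0}^*G\tau_zu_j\quad(j=1,2),\qquad\varphi_{j,z}=q_tU_tU_{t_0}^*G\tau_zu_j\quad(j=3,4).
\]
Since the $u_j$ are Schwartz functions,
\begin{equation}\label{eq:bessel}
\sum_{z}|\varphi_{j,z}\rangle\langle\varphi_{j,z}|\le C .
\end{equation}
Let $M_z(t)=\br{\varphi_{3,z}\otimes\varphi_{4,z},v\,(\varphi_{1,z}\wedge\varphi_{2,z})}$. By \eqref{eq:band}, $|M_z(t_0)|\ge2c_0$. Differentiating in time replaces $v$ by
\[
\nabla v\cdot(p_1-p_2)-i\hbar\Delta v=t^{-1}\nabla v\cdot(x_1-x_2-J_{t,1}+J_{t,2})-i\hbar\Delta v .
\]
Hence $|\dot M_z|\le C\hbar$, by \eqref{eq:decay}. There is thus a fixed $c_1\in(0,1]$ such that
\begin{equation}\label{eq:M}
|M_z(t)-M_z(t_0)|\le c_0\qquad\text{for }t_0\le t\le t_1:=(1+c_1)t_0 .
\end{equation}

\emph{Step 3: a commutator.} Let $t\ge t_0$ and $v_x=v(x-\cdot)$. By \eqref{eq:decay}, $\|e_x\|^2=\omega(x,x)\le C$ and $\|v_x\omega\|_\HS\le C$. We subtract $\frac12v(0)d\Gamma(1)$ from $\cV$, which does not affect \eqref{eq:gen}. Then
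\begin{equation}\label{eq:comm}
[a(\varphi),\cV]=\int\overline{\varphi(x)}\,\delta n(v_x)a_x\,dx=\mathcal A(\varphi)^*-a(\mathcal X\varphi)+\int\overline{\varphi(x)}\,\mathcal C_x\,dx,
\end{equation}
where
\[
\mathcal A(\varphi)=\int\varphi(x)e_xb(v_x)\,dx,\qquad\mathcal C_x=\delta n(v_x)c_x+e_x^*\big(b(v_x)+d(v_x)\big).
\]
Lemma \ref{lem:b} gives
\begin{equation}\label{eq:C}
\int\|\mathcal C_x\psi\|^2dx\le C\br{\psi,\cN^3\psi}.
\end{equation}
Moreover, each term on the right of \eqref{eq:comm}, applied to $\psi$, has norm at most $C\|\varphi\|\|(\cN+1)\psi\|$. For $a(\mathcal X\varphi)$ this follows from $\|\mathcal X\|\le C\|\hat v\|_1$. For the term $d(v_x)c_x$, write $v(x)=\int\hat v(k)e^{ik\cdot x}dk$ and use
\[
\int\overline{\varphi(x)}\,d(v_x)c_x\,dx=\int\hat v(k)\,d(e^{-ik\cdot})\,a(qe^{-ik\cdot}\varphi)\,dk .
\]
For all other terms it follows from Lemma \ref{lem:b} and the Cauchy--Schwarz inequality in $x$. Each term changes $\cN$ by at most three, so the adjoints satisfy the same bound.

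\emph{Step 4: conclusion.} Let $\alpha_{j,z}=a^*(\varphi_{j,z})$ for $j=1,2$ and $\alpha_{j,z}=a(\varphi_{j,z})$ for $j=3,4$. These operators are uniformly bounded and lower $\cN$ by one. By \eqref{eq:bessel}, $\sum_z\alpha_{j,z}^*\alpha_{j,z}\le C\cN$. The product $O_z=\alpha_{1,z}\alpha_{2,z}\alpha_{3,z}\alpha_{4,z}$ preserves the $N$-particle sector, and by \eqref{eq:gen},
\begin{equation}\label{eq:O}
i\partial_t\br{O_z}_t=\hbar^2\br{[O_z,\cV]}_t .
\end{equation}
We expand the commutator by the Leibniz rule. Three of the four terms end with $\alpha_{4,z}$. In the fourth we insert \eqref{eq:comm}, and move $\alpha_{3,z},\alpha_{2,z},\alpha_{1,z}$ to the right through $\mathcal A(\varphi_{4,z})^*-a(\mathcal X\varphi_{4,z})$. The full contraction with $\mathcal A^*$ equals $-M_z(t)$. Every other term produced in this way ends with some $\alpha_{j,z}$. With $\psi=\psi_{N,t}$, Step 3 gives
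\begin{equation}\label{eq:err}
\big|\br{[O_z,\cV]}_t+M_z(t)\big|\le C\|(\cN+1)\psi\|\sum_{j=1}^4\|\alpha_{j,z}\psi\|+C\Big\|\int\overline{\varphi_{4,z}(x)}\,\mathcal C_x\psi\,dx\Big\| .
\end{equation}

Define $\epsilon$ by $\epsilon^3N=\max_{t_0\le t\le t_1}\br{(\cN_t+1)^3}_t$. On this interval, $\br{\cN_t}_t\le\|(\cN+1)\psi\|\le\epsilon/\hbar$. The averages over $z\in\mathcal Z$ of $\|\alpha_{j,z}\psi\|$ and of $|\br{O_z}_t|$ are therefore at most $C(\br{\cN_t}_t/N)^{1/2}\le C\epsilon^{1/2}\hbar$. By \eqref{eq:bessel} and \eqref{eq:C}, the average of the right side of \eqref{eq:err} is at most $C\epsilon^{3/2}$.

Integrate \eqref{eq:O} over $[t_0,t_1]$, take absolute values, and average over $z$. By \eqref{eq:M},
\[
c_0c_1\hbar\le C\hbar\,(\epsilon^{1/2}+\epsilon^{3/2}).
\]
Hence $\epsilon\ge c$, which proves the first claim. The second follows from $\br{\cN_t^3}_t^2\le\br{\cN_t}_t\br{\cN_t^5}_t$ and Theorem \ref{thm:main}.
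\end{proof}

\subsection{Proof of Corollary \ref{cor}}

\begin{proof}
By \eqref{eq:trace} we may replace $\gamma_{N,t}$ by $\omega_t$. The quantum term becomes $N^{-1}\Tr e^{i\eta\cdot(J(t),p(t))}\omega_0$, with $J(t)=x(t)-tp(t)$. For $t\le T$, Duhamel's formula and Lemma \ref{lem:inter} show that it equals
\[
\int e^{i\eta\cdot(X_t-tP_t,\,P_t)}m^N\,d\zeta+O_{T,\eta}(\sqrt\hbar).
\]
By Lemma \ref{lem:initial} and Proposition \ref{prop:decay}, this converges to the Vlasov term, uniformly on $[0,T]$.

For $t\ge T$, \eqref{eq:newton} and \eqref{eq:decay} give $\|J(t)-J(T)\|+\|p(t)-p(T)\|\le C/T$. So the quantum term changes by at most $C|\eta|/T$ after time $T$. The Vlasov term changes by at most $C|\eta|\int_T^\infty\br s\|F_s^\cl\|_\infty ds$. Let $N\to\infty$ and then $T\to\infty$.
\end{proof}

\end{document}
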